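\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PR}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Invariance Principle with unbounded Functionals for symmetric Diffusions in a degenerate ergodic Random Medium: the exact Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the diffusion on $\R^d$ generated by $\nabla\cdot(a^\omega\nabla\,)$, where $a^\omega$ is stationary and ergodic with $a\in L^p$ and $a^{-1}\in L^q$. For every $d\ge2$ and all $p,q\in[1,\infty]$ we prove a quenched invariance principle and find exactly how fast a functional of the path may grow if its quenched expectation is to converge. For finite $p$ the threshold is a stretched exponential below the line $1/p+1/q=2/(d-1)$, is $\exp(C(\log\rho)^{d/(d-1)})$ on the line (with one exceptional point), and is $\rho^{2p}$ above it. Every faster growth fails in some scalar medium.
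\end{abstract}

\section{Description of the Main Result}

This paper concerns the long time behaviour of the diffusion $X$ on $\R^d$, $d\geq2$, with formal generator
\[
L^\omega u=\nabla\cdot(a^\omega\nabla u),\qquad a^\omega(x)=a(\tau_x\omega).
\]
Here $\{\tau_x\}_{x\in\R^d}$ is a jointly measurable, measure preserving and ergodic group acting on a probability space $(\Omega,\mathcal G,\mu)$, and $a$ is a random symmetric matrix. We suppose that, for some positive random variables $\lambda,\Lambda$ and some $p,q\in[1,\infty]$,
\begin{itemize}
\item[$(a.1)$] $\lambda|\xi|^2\le\langle a\xi,\xi\rangle\le\Lambda|\xi|^2$ for all $\xi\in\R^d$, $\mu$-a.s.;
\item[$(a.2)$] $\Lambda\in L^p(\mu)$ and $\lambda^{-1}\in L^q(\mu)$;
\item[$(a.3)$] $x\mapsto\Lambda(\tau_x\omega)$ and $x\mapsto\lambda^{-1}(\tau_x\omega)$ belong to $L^\infty_{loc}(\R^d)$, $\mu$-a.s.
\end{itemize}
No relation between $p$ and $q$ is imposed. The qualitative condition $(a.3)$ is taken from \cite{CD}, where it serves to define the law $\PR^\omega_x$ of $X$ for every starting point.

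Chiarini and Deuschel \cite[Theorem 1.1]{CD} proved two statements when $1/p+1/q<2/d$. For almost every $\omega$ the rescaled process converges in law to a non-degenerate Brownian motion, and the second moments of $X_t/\sqrt t$ converge. The same condition had appeared on the lattice in \cite{ADS}. Bella and Sch\"affner obtained the sublinearity of the corrector for $1/p+1/q<2/(d-1)$ in \cite{BS1}, and the lattice invariance principle in that range in \cite{BS2}. The underlying local boundedness of solutions fails on and above the line $1/p+1/q=2/(d-1)$ when $d\ge3$ and $1<p,q<\infty$, see \cite{AAKT}. It was expected that $p=q=1$ suffices for convergence in law \cite[Section 1]{CD}. This was shown for the planar lattice in \cite{Bi} and for periodic potentials in \cite{BM}, while moments of order less than one do not suffice on the lattice \cite{BBT}.

Convergence in law controls only bounded functionals. For unbounded ones, such as moments, one needs the tails of the displacement. Off-diagonal heat kernel bounds are proved in \cite{Ta} for continuous coefficients and $1/p+1/q<2/d$, but in the intrinsic metric, which need not be comparable to the Euclidean one.

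We determine, for all $d,p,q$, which unbounded functionals are allowed. Call a non-decreasing function $\Phi:[0,\infty)\to[1,\infty)$ \emph{admissible} if, as $\rho\to\infty$, it satisfies the condition in the relevant row of the table.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|l|l}
(A)& $p=\infty$ & $\log\Phi(\rho)=o(\rho^2)$\\
(B)& $p<\infty$, $\ \frac1p+\frac1q<\frac2{d-1}$ & $\log\Phi(\rho)=O(\rho^\beta)$\\
(C)& $p<\infty$, $\ \frac1p+\frac1q=\frac2{d-1}$, $\ (d,p,q)\ne(3,1,\infty)$ & $\log\Phi(\rho)=O\bigl((\log\rho)^{d/(d-1)}\bigr)$\\
(D)& all other cases & $\Phi(\rho)=O(\rho^{2p})$
\end{tabular}
\end{center}
The exponent in case (B) is
\[
\beta:=2\,\frac{\frac2{d-1}-\frac1q-\frac1p}{\frac2{d-1}-\frac1q+\frac1p}\in(0,2).
\]

\begin{theorem}\label{thm:main}
Assume $(a.1)$, $(a.2)$ and $(a.3)$. There is a Brownian motion $\mathsf W$, with deterministic positive definite covariance matrix $\mathbf D$, such that the following holds for $\mu$-almost all $\omega$. If $T>0$, $\Phi$ is admissible, and $F:C([0,T],\R^d)\to\R$ is continuous with $|F(w)|\le\Phi(\|w\|_\infty)$, then
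\[
\lim_{t\to\infty}\E^\omega_0\Bigl[F\bigl((X_{st}/\sqrt t)_{s\le T}\bigr)\Bigr]=E[F(\mathsf W)].
\]
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $d\ge2$ and $p,q\in[1,\infty]$. If a non-decreasing $\Phi:[0,\infty)\to[1,\infty)$ is not admissible, there is a scalar stationary ergodic medium satisfying $(a.1)$, $(a.2)$ and $(a.3)$ in which
\[
\limsup_{t\to\infty}\E_0^\omega\bigl[\Phi(|X_t|/\sqrt t)\bigr]=\infty,\qquad\mu\text{-a.s.}
\]
\end{theorem}

\begin{remark}
Quadratic growth is always admissible, so both conclusions of \cite[Theorem 1.1]{CD} hold as soon as $\E_\mu[\Lambda]+\E_\mu[\lambda^{-1}]<\infty$. In cases (A)--(C) all moments converge. In case (D) the moments of order at most $2p$ converge, and no higher moment need stay bounded. The number of convergent moments thus drops from infinity to $2p$ across the critical line.
\end{remark}

\paragraph{Description of the method}
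Convergence in law and case (A) come from an inequality of Bernstein type with a random prefactor, which replaces the uniform sublinearity of the corrector. We conjugate the generator by an exponential, as in Davies' method \cite{Da}, but on the probability space. The resolvent correctors of Kipnis and Varadhan \cite{KV} then give approximate supersolutions whose errors are square summable over dyadic scales.

For case (D) we apply the forward and backward martingale decomposition of Lyons and Zheng \cite{LZ} to the excursions from a level set of the maximal function which we want to bound.

For cases (B) and (C) we use Sobolev's inequality on well chosen spheres, an idea taken from \cite{BS1}. In place of local boundedness we prove a bound at a single point, by an iteration in the style of Kilpel\"ainen and Mal\'y \cite{KM}. The exponent $d/(d-1)$ comes from counting the holes of a stationary set, in the spirit of the porosity estimates of \cite{JM,KR}.

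The counterexamples are trees of conducting wires in insulating sheaths. Straight insulated wires appear in the examples of unbounded solutions in \cite{AAKT} and the works quoted there. A superposition of periodic patterns on widely separated scales was used in \cite{BBT}.

Section \ref{sec:sph} contains the tail estimates in cases (B) and (C). Section \ref{sec:corr} gives the exponential inequality and the convergence in law. Section \ref{sec:proof} treats the moment of order $2p$ and completes the proof of Theorem \ref{thm:main}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:opt}.

\section{Sobolev's inequality on spheres and exit times}\label{sec:sph}

\subsection{Notation and regular points}

Throughout the paper $n:=d-1$ and $X_t^*:=\sup_{s\le t}|X_s|$. The ball and the sphere of radius $r$ about the origin are $B_r$ and $S_r$, and $\|v\|_{U,r}:=(\fint_U|v|^r)^{1/r}$. When $\omega$ is fixed we regard $a,\lambda,\Lambda$ as functions on $\R^d$. By $(a.3)$ the operator is uniformly elliptic on bounded sets, so weak solutions are continuous.

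In this section we are in case (B) or (C), and we put
\[
\vartheta:=\frac{n/p}{2-n/q}\in(0,1].
\]
In case (C) we have $\vartheta=1$, and in case (B) we have $\beta=2(1-\vartheta)/(1+\vartheta)$. The Gagliardo--Nirenberg--Sobolev inequality on $S_1$ reads
\begin{equation}\label{eq:GN}
\|v\|_{2p/(p-1)}\le C\|\nabla v\|_{2q/(q+1)}^\vartheta\|v\|_2^{1-\vartheta}+C\|v\|_2 .
\end{equation}
(It is false at the excluded point $(d,p,q)=(3,1,\infty)$.) Since $1/q<2/n$, the embedding $W^{1,2q/(q+1)}(S_1)\subset L^2(S_1)$ is compact. Hence for every $\gamma>0$
\begin{equation}\label{eq:Ehr}
\|v\|_2^2\le\gamma\|\nabla v\|^2_{2q/(q+1)}+C_\gamma\|v\|_1^2 .
\end{equation}

We call the origin \emph{$(\eps,K)$-regular} if for every $s>0$ we have $\fint_{B_s}(\Lambda+\lambda^{-1})\le K$, and there is a set $G_s\subset(s,2s)$ with $|G_s|\ge s/2$ such that for $r\in G_s$ and $v\in H^1(S_r)$
\begin{align}
\fint_{S_r}\Lambda v^2&\le\eps\Bigl(s^2\fint_{S_r}\lambda|\nabla v|^2\Bigr)^\vartheta\Bigl(\fint_{S_r}v^2\Bigr)^{1-\vartheta}+K\fint_{S_r}v^2,\label{eq:R1}\\
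\fint_{S_r}\Lambda v^2&\le2\eps s^2\fint_{S_r}\lambda|\nabla v|^2+K\Bigl(\fint_{S_r}|v|\Bigr)^2.\label{eq:R2}
\end{align}
Regularity of other points is defined by translation. To a set $G\subset(s,2s)$ we attach the cutoff $\eta_G(x):=|G\cap(|x|,\infty)|/|G|$. It equals $1$ on $B_s$, vanishes outside $B_{2s}$, and $|\nabla\eta_G|=1_G(|x|)/|G|$.

\begin{lemma}\label{lem:reg}
For every $\eps>0$, almost all of $\Omega$ is covered by countably many measurable sets, on each of which the origin is $(\eps,K)$-regular for some constant $K\geq1$.
\end{lemma}
\begin{proof}
We use the ergodic theorem for large $s$ and $(a.3)$ for bounded $s$. Almost surely,
\[
\sup_{s>0}\bigl(\|\lambda^{-1}\|_{B_s,q}+\|\Lambda\|_{B_s,p}\bigr)<\infty,\qquad
\sup_{s>0}\|(\Lambda-K_0)^+\|_{B_s,p}\to0\quad\text{as }K_0\to\infty.
\]
For integers $b,K_0\ge1$, consider the event that the first supremum is at most $b$ and the second at most $c\eps/b$. By Chebyshev's inequality, $\|\lambda^{-1}\|_{S_r,q}\le Cb$ and $\|(\Lambda-K_0)^+\|_{S_r,p}\le Cc\eps/b$ for half of the radii in $(s,2s)$. For these radii H\"older's inequality gives
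\[
\fint_{S_r}\Lambda v^2\le K_0\fint_{S_r}v^2+\frac{Cc\eps}b\|v\|^2_{S_r,2p/(p-1)},\qquad
\|\nabla v\|^2_{S_r,2q/(q+1)}\le Cb\fint_{S_r}\lambda|\nabla v|^2 .
\]
With $c=c(d,p,q)$ small, \eqref{eq:GN} yields \eqref{eq:R1}. Young's inequality and \eqref{eq:Ehr} then yield \eqref{eq:R2}, after enlarging $K$.
\end{proof}

\begin{lemma}\label{lem:point}
There is $\eps_0(d)>0$ with the following property. If the origin is $(\eps_0,K)$-regular, and $u\in H^1(B_s)$ is continuous and non-negative with $\nabla\cdot(a\nabla u)\ge0$, then
\[
u(0)^2\le C(d,K)\fint_{B_s}\bigl(s^2\langle a\nabla u,\nabla u\rangle+u^2\bigr).
\]
\end{lemma}
\begin{proof}
Let $s_j=2^{-j}s$ and $l_0=0$. With $N$ to be chosen, define recursively
\[
v_j=(u-l_j)^+,\quad m_j=\fint_{B_{s_j}}v_j,\quad e_j^2=s_j^2\fint_{B_{s_j}}\langle a\nabla v_j,\nabla v_j\rangle,\quad l_{j+1}=l_j+Nm_j .
\]
Below $C$ depends only on $d$. There is $G\subset G_{s_{j+1}}$ with $|G|\ge s_{j+1}/4$ on which $\fint_{S_r}v_j\le Cm_j$. We use $\eta=\eta_G$ in Caccioppoli's inequality $\int\eta^2\langle a\nabla v_j,\nabla v_j\rangle\le4\int\Lambda v_j^2|\nabla\eta|^2$. By \eqref{eq:R2}, for small $\eps_0$,
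\[
e_{j+1}\le\tfrac14e_j+C\sqrt K\,m_j .
\]
The set $\{v_{j+1}>0\}$ fills at most a fraction $1/N$ of $B_{s_j}$. So H\"older's inequality and the embedding $W^{1,1}\subset L^{d/(d-1)}$ give
\[
m_{j+1}\le2^dN^{-1/d}\|v_j\|_{B_{s_j},d/(d-1)}\le CN^{-1/d}(\sqrt K\,e_j+m_j).
\]
For $N=N(d,K)$ large, the quantity $e_j+4C\sqrt K\,m_j$ is therefore at least halved at each step. Hence $l_\infty:=\lim l_j\le C(d,K)(e_0+m_0)$ and $\fint_{B_{s_j}}(u-l_\infty)^+\le m_j\to0$. By continuity $u(0)\le l_\infty$.
\end{proof}

\subsection{Holes of a stationary set}

Let $\mu(\Omega')>0$ and $\mathcal S:=\{x:\tau_x\omega\in\Omega'\}$. Call a subset of $\R^d$ \emph{empty} if it meets $\mathcal S$ in a null set. Call a radius $r$ \emph{$\delta$-bad} if $B(x,\delta r)$ is empty for some $x\in S_r$.

\begin{lemma}\label{lem:holes}
Almost surely, $\int_1^\infty1\{r\text{ is $\delta$-bad}\}\,\frac{dr}r=o(\delta^{-n})$ as $\delta\to0$.
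\end{lemma}
\begin{proof}
Independently of $\omega$, take nested dyadic grids $U_k+2^k\Z^d$, $k\ge0$, with $U_k$ uniform modulo $2^k$. Let $Q_k$ be the grid cube of side $2^k$ containing $0$. Let $\mathcal F_k$ be generated by the environment and the grids as seen from the lowest corner of $Q_k$. These $\sigma$-fields decrease in $k$. By stationarity, given $\mathcal F_{k+1}$, the cube $Q_k$ is uniformly distributed among the $2^d$ children of $Q_{k+1}$.

Let $W_l$ be the union of the empty cubes of side $2^l$ whose parent is not empty. These sets are disjoint, so the numbers $\pi_l=P(0\in W_l)$ have sum at most $1$. Cover $W_l\cap Q_{l+i}$ by dyadic subcubes of $Q_{l+i}$ of side at least $2^l$, and let $2^{l+i}x_{l,i}$ be the least possible sum of their sides. Then $x_{l,i}\in[0,1]$ is $\mathcal F_{l+i}$-measurable and $Ex_{l,0}=\pi_l$. Covering each child separately gives
\[
x_{l,i+1}\le2^{n}E[x_{l,i}\mid\mathcal F_{l+i+1}].
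\]
Put $T_i=2^{-in}\sum_{l\ge0}x_{l,i}$. Then $ET_i\le\sum_l\min(2^{-in},\pi_l)\to0$, so $\liminf T_i=0$ a.s. Moreover
\[
T_{i+1}\le T_i+\Delta_i,\qquad\Delta_i:=2^{-in}\sum_l\bigl(E[x_{l,i}\mid\mathcal F_{l+i+1}]-x_{l,i}\bigr).
\]
The terms of this sum are orthogonal, so $E\Delta_i^2\le2^{-in}ET_i\le2^{-in}$. Thus $\sum|\Delta_i|<\infty$, and $T_i\to0$ a.s.

Let $\delta=16\sqrt d\,2^{-i}$ and $k\ge i$. Suppose that $Q_k$ is not empty and contains $B_{2^k/6}$. If $r\in[2^{k-4},2^{k-3}]$ is $\delta$-bad, then $S_r$ meets an empty cube of side $2^{k-i}$, hence meets $W_{k-j}\cap Q_k$ for some $j\le i$. So these radii have measure at most $C\sum_{j\le i}x_{k-j,j}$ with respect to $dr/r$. The sum over $k$ is at most $C\sum_{j\le i}2^{jn}T_j=o(2^{in})$.

We apply this to the $2^d$ systems of grids with offsets $U_k+(-2)^ke/3$, $e\in\{0,1\}^d$. Each system is nested and has the same law as the first. For every $k$, one of them has $Q_k\supset B_{2^k/6}$. Almost surely only finitely many $Q_k$ are empty, and the scales $k<i$ contribute $O(i)$. General $\delta$ follow by monotonicity.
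\end{proof}

\subsection{Tails of the displacement}

\begin{proposition}\label{prop:tail}
For almost all $\omega$ and every $m>0$ there is $\rho_0$ such that for $\rho\ge\rho_0$
\[
\sup_{t\ge1}\PR_0^\omega(X_t^*\ge\rho\sqrt t)\le
\begin{cases}\exp(-m\rho^\beta)&\text{in case (B)},\\ \exp\bigl(-m(\log\rho)^{d/(d-1)}\bigr)&\text{in case (C)}.\end{cases}
\]
\end{proposition}
\begin{proof}
Let $R=\rho\sqrt t$, let $\sigma$ be the exit time from $B_R$, and put $u(x)=\E_x^\omega[e^{-\kappa\sigma}]$ with $\kappa>0$. Then $0<u\le1$, $\nabla\cdot(a\nabla u)=\kappa u$ in $B_R$, and $\PR_0^\omega(X_t^*\ge R)\le e^{\kappa t}u(0)$. Let $I$ be the measure $(\langle a\nabla u,\nabla u\rangle+\kappa u^2)\,dx$ and write $I(r)=I(B_r)$. For cutoffs $\eta$ in $B_R$,
\begin{equation}\label{eq:cacc}
\int\eta^2\,dI\le4\int\Lambda u^2|\nabla\eta|^2 .
\end{equation}
In particular $I(R/2)\le C(\omega)R^{d-2}$. Together with Lemmas \ref{lem:reg} and \ref{lem:point}, this gives
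\begin{equation}\label{eq:u0}
u(0)^2\le C(\omega)\Bigl(\frac Rs\Bigr)^{d-2}\frac{I(s)}{I(R/2)},\qquad\kappa^{-1/2}\le s\le R/2 .
\end{equation}

\emph{Case (B).} Fix $\eps>0$, and let the origin be $(\eps,K)$-regular. Take $s=R/4$, $\kappa=\rho^\beta/t$ and $z=\kappa s^2=\rho^{\beta+2}/16$. For almost every $r\in G_s$, the equation and \eqref{eq:R1} give
\[
I(r)=\int_{S_r}u\,\langle a\nabla u,x/r\rangle\le\Bigl(I'(r)\int_{S_r}\Lambda u^2\Bigr)^{1/2}\le s\bigl(\eps z^{\vartheta-1}+Kz^{-1}\bigr)^{1/2}I'(r).
\]
For large $\rho$ we have $Kz^{-1}\le\eps z^{\vartheta-1}$. Integrate $(\log I)'$ over $G_s$ and use $(\beta+2)(1-\vartheta)/2=\beta$. This gives $I(s)\le\exp(-c\eps^{-1/2}\rho^\beta)I(R/2)$ with $c>0$ absolute. Since $e^{\kappa t}=\exp(\rho^\beta)$ and $\eps$ is arbitrary, the claim follows from \eqref{eq:u0}.

\emph{Case (C).} Fix a small $\eps=\eps(d)$. Let $\Omega'$ be one of the sets of Lemma \ref{lem:reg} with positive measure, so that all points of $\mathcal S$ are $(\eps,K)$-regular. Take $\kappa=1/t$, $J=\log\rho$ and $\delta=1/(MJ^{1/n})$, where $M$ is any fixed number.

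Let $r\in[\sqrt{\rho t},R/4]$ be a radius which is not $\delta$-bad. Choose a maximal $\delta r$-separated subset of $S_r$, and a point $x_i\in\mathcal S$ within $\delta r$ of each of its elements. With $s=3\delta r$, the balls $B(x_i,s)$ cover a neighbourhood of $S_r$. The balls $B(x_i,2s)$ have bounded overlap and lie in $B_{(1+7\delta)r}$. Let $\eta_i$ be the cutoff centred at $x_i$ attached to the set $G_s$ of that point. We use $\eta=\max(1_{B_r},\max_i\eta_i)$ in \eqref{eq:cacc}. By \eqref{eq:R1} with $\vartheta=1$,
\[
I(r)\le C(d)\Bigl(\eps+\frac K{\kappa s^2}\Bigr)I(e^{7\delta}r)\le e^{-1}I(e^{7\delta}r).
\]
The last step holds for large $\rho$, because $\kappa s^2\ge\delta^2\rho\to\infty$.

The interval $[\sqrt{\rho t},R/4]$ has logarithmic length $J/2-\log4$. By Lemma \ref{lem:holes} the bad radii occupy $o(\delta^{-n})=o(J)$ of it, uniformly in $t\geq1$. So for large $\rho$ it contains at least $J/(42\delta)$ radii which are not bad and whose successive ratios are at least $e^{7\delta}$. Hence $I(\sqrt{\rho t})\le\exp(-MJ^{d/n}/42)\,I(R/2)$. Since $M$ is arbitrary, \eqref{eq:u0} ends the proof.
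\end{proof}

\section{Environment process and Corrector}\label{sec:corr}

In this section only $p=q=1$ is used.

\subsection{Known facts}

Let $\mathbf P=\int\mu(d\omega)\PR_0^\omega$, with expectation $\mathbf E$, and let $\psi_t=\tau_{X_t}\omega$. Let $L^2(a)$ be the Hilbert space of $V:\Omega\to\R^d$ with $\E_\mu\langle aV,V\rangle<\infty$. Let $\mathcal C$ be the linear span of the functions $\int f(\tau_x\omega)w(x)\,dx$ with $f\in L^\infty(\mu)$ and $w\in C_0^\infty(\R^d)$. Let $\mathcal V$ be the closure in $L^2(a)$ of $\{\xi+\nabla f:\xi\in\R^d,\ f\in\mathcal C\}$. By a \emph{cocycle} we mean a function $\phi(x,\omega)$, continuous and $H^1_{loc}$ in $x$, with $\phi(0,\omega)=0$ and $\nabla\phi(x,\omega)=V(\tau_x\omega)$ for some $V\in\mathcal V$.

We use three facts.
\begin{itemize}
\item[(F1)] The diffusion is conservative and covariant under translations. Under $\mathbf P$ the process $\psi$ is a stationary, reversible and ergodic Markov process. The time reversal $r_N:(\omega,(X_s)_{s\le N})\mapsto(\psi_N,(X_{N-s}-X_N)_{s\le N})$ preserves $\mathbf P$.
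\item[(F2)] There are cocycles $\chi^1,\dots,\chi^d$, the correctors, with gradients in the closure of $\{\nabla f:f\in\mathcal C\}$. For almost all $\omega$, the process $X_t-\chi(X_t)$ is a $\PR_0^\omega$-martingale whose diffusive rescaling converges in law to a Brownian motion $\mathsf W$. Its covariance $\mathbf D$ is deterministic and positive definite.
\item[(F3)] For every cocycle $\phi$ there is a continuous martingale $M$, starting at $0$, with $\langle M\rangle_t=2\int_0^t\langle aV,V\rangle(\psi_s)\,ds$ and
\[
\phi(X_t)=\tfrac12M_t-\tfrac12(M_N-M_{N-t})\circ r_N,\qquad0\le t\le N,\quad\mathbf P\text{-a.s.}
\]
In particular $\mathbf E\sup_{t\le N}\phi(X_t)^2\le CN\,\E_\mu\langle aV,V\rangle$.
\end{itemize}
Facts (F1) and (F2) are proved in \cite[Sections 3--5]{CD}. Those proofs use higher moments only to place $\chi$ in the local Dirichlet space. Under $(a.3)$ this space is $H^1_{loc}$ and the inclusion is automatic. Fact (F3) is the Lyons--Zheng decomposition \cite{LZ}, \cite[Section 5.7]{FOT}, transferred from almost every starting point to the origin by stationarity. Since the semigroup of $\psi$ is self-adjoint, the chain $(\psi_j)_{j\in\mathbb N}$ is ergodic as well.

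\subsection{An exponential inequality}

\begin{proposition}\label{prop:exp}
Let $\phi$ be a cocycle with gradient $V$. Put $\theta=1+\langle aV,V\rangle$ and $A_t=\int_0^t\theta(\psi_s)\,ds$. There is a random variable $H$, with $\E_\mu[H^2]\le C\,\E_\mu[\theta]$ for an absolute constant $C$, such that for almost all $\omega$ and all $t,T,L>0$
\[
\PR_0^\omega\Bigl(\sup_{s\le t}\phi(X_s)>L,\ A_t<T\Bigr)\le H(\omega)\exp\Bigl(-\frac{L^2}{128\,T}\Bigr).
\]
\end{proposition}
\begin{proof}
We may assume that $V=\xi+\nabla f$ with $f\in\mathcal C$. Indeed, let such fields $V_j$ converge to $V$ in $L^2(a)$. By (F3), along a subsequence, $\phi_j(X)\to\phi(X)$ and $A^j\to A$ locally uniformly, $\mathbf P$-a.s. Fatou's lemma then gives the claim with $H=\liminf H_j$. So $\phi$ is smooth and $\theta$ is locally bounded in $x$.

Let $\mathcal H$ be the space of $v\in L^2(\theta\,d\mu)$ such that $x\mapsto v(\tau_x\omega)$ is a.s.\ in $H^1_{loc}$, with stationary gradient $\nabla v\in L^2(a)$. It is a Hilbert space containing $\mathcal C$, and the usual chain and product rules hold in it. In Steps 1--3, integrals and $\|\cdot\|_2$ refer to the measure $\theta\,d\mu$. For vectors we write $P\cdot Q=\theta^{-1}\langle aP,Q\rangle$ and $|P|^2=P\cdot P$, so that $|V|\le1$. For $\kappa\in4^\Z$ put $Dv=\kappa^{-1/2}\nabla v$ and $\|v\|_\kappa^2=\int(v^2+|Dv|^2)$.

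\emph{Step 1: the resolvent corrector.} Let $h=h_\kappa\in\mathcal H$ solve
\begin{equation}\label{eq:h}
\int(V-Dh)\cdot Dv=\int hv,\qquad v\in\mathcal H .
\end{equation}
Let $\nabla=OS$ be the polar decomposition of the closed, densely defined operator $\nabla:L^2(\theta\,d\mu)\to L^2(a)$. Then $h_\kappa=\sqrt\kappa\,S(\kappa+S^2)^{-1}O^*V$. Since $\sum_\kappa\kappa s^2/(\kappa+s^2)^2$ is bounded in $s$, the spectral theorem gives
\begin{equation}\label{eq:sq}
\sum_{\kappa\in4^\Z}\|h_\kappa\|_2^2\le C\,\E_\mu\langle aV,V\rangle .
\end{equation}
Let $\bar h=(-1)\vee h\wedge1$. Testing \eqref{eq:h} with $h-\bar h$ gives $\int_{|h|>1}(V-Dh)\cdot Dh\ge0$. Hence
\begin{equation}\label{eq:trunc}
\int|Dh-D\bar h|^2=\int_{|h|>1}|Dh|^2\le\int_{|h|>1}|V|^2\le\|h\|_2^2 .
\end{equation}

\emph{Step 2: an approximate supersolution.} With $\alpha=1/4$, define
\[
\mathcal B(u,v)=\int(Du+\alpha uV)\cdot(Dv-\alpha vV)+\int uv .
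\]
This form is bounded on $\mathcal H$, and $\mathcal B(v,v)\ge\frac12\|v\|_\kappa^2$. Put $g=1-\alpha\bar h-\frac\alpha2\bar h^2\in[\frac12,\frac32]$. We claim that
\begin{equation}\label{eq:super}
\mathcal B(g,v)\ge-C\|h\|_2\|v\|_\kappa,\qquad0\le v\in\mathcal H .
\end{equation}
By truncation we may take $v$ bounded. Write $\simeq$ for equality up to an error $C\|h\|_2\|v\|_\kappa$. We have
\[
Dg+\alpha gV=\alpha(1+\bar h)(V-D\bar h)+\alpha(g-1-\bar h)V,\qquad|g-1-\bar h|\le2|h|.
\]
By \eqref{eq:trunc}, and by \eqref{eq:h} tested with $(1+\bar h)v$,
\[
\int(1+\bar h)(V-D\bar h)\cdot Dv\simeq\int(1+\bar h)(V-Dh)\cdot Dv\simeq\int v\bigl(|D\bar h|^2-V\cdot D\bar h\bigr).
\]
Therefore
\[
\mathcal B(g,v)\simeq\int v\Bigl[g+\alpha\bigl(|D\bar h|^2-V\cdot D\bar h\bigr)-\alpha^2(1+\bar h)(V-D\bar h)\cdot V\Bigr].
\]
With $z=|D\bar h|$, the bracket is at least $\frac12+\frac14(z^2-z)-\frac18(1+z)>0$. This proves \eqref{eq:super}.

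\emph{Step 3: an exact supersolution.} We apply Stampacchia's theorem on variational inequalities to the cone of non-negative elements of $\mathcal H$. It gives $v_\kappa\ge0$ such that $u=g+v_\kappa$ satisfies $\mathcal B(u,w)\ge0$ for all $w\ge0$, and $\mathcal B(u,v_\kappa)=0$. Then $\frac12\|v_\kappa\|_\kappa^2\le-\mathcal B(g,v_\kappa)$, so $\|v_\kappa\|_2\le C\|h_\kappa\|_2$ by \eqref{eq:super}. By \eqref{eq:sq}, the variable $H:=3+2(\sum_\kappa v_\kappa^2)^{1/2}$ has the required second moment, and $1\le2u\le H$ for every $\kappa$.

\emph{Step 4: comparison.} Take $w(\omega)=\int f_0(\tau_{-x}\omega)w_0(x)\,dx$, with $f_0\ge0$ bounded and $0\le w_0\in C_0^\infty(\R^d)$. By stationarity, the inequalities $\mathcal B(u,w)\ge0$ show that for almost all $\omega$ the function
\[
U(x)=2e^{\alpha\sqrt\kappa\,\phi(x)}u(\tau_x\omega)\ \ge\ e^{\alpha\sqrt\kappa\,\phi(x)}
\]
satisfies $\nabla\cdot(a\nabla U)\le\kappa\theta U$ weakly in $\R^d$. Again by stationarity, the origin is a.s.\ a Lebesgue point of $U$.

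Let $\sigma$ be the hitting time of a finite union of closed balls contained in $\{\phi>L\}$, and let $\sigma'$ be the exit time from a larger ball. By the weak maximum principle,
\[
\E_x^\omega[e^{-\kappa A_\sigma};\sigma<\sigma']\le e^{-\alpha\sqrt\kappa L}U(x)\qquad\text{for a.e. }x.
\]
The left hand side is continuous at $0$, so the bound holds at $x=0$. Exhausting $\R^d$ and $\{\phi>L\}$, we bound the probability in the statement by $H\exp(\kappa T-\sqrt\kappa L/4)$. It remains to choose $\sqrt\kappa\in[L/(16T),L/(8T)]$.
\end{proof}

\begin{corollary}\label{cor:law}
For almost all $\omega$, the process $(X_{st}/\sqrt t)_{s\ge0}$ converges in law under $\PR_0^\omega$ to $\mathsf W$.
\end{corollary}
\begin{proof}
Fix $k$ and $\gamma,\delta>0$. Choose $f\in\mathcal C$ such that the cocycles $\phi_\pm=\pm\gamma^{-1}(\chi^k(x,\omega)-f(\tau_x\omega)+f(\omega))$ have $\E_\mu[\theta]<2$. By the ergodic theorem $A_t<2t$ for all large $t$, $\mathbf P$-a.s. Since $f$ is bounded, Proposition \ref{prop:exp} gives
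\[
\limsup_{t\to\infty}\PR_0^\omega\Bigl(\sup_{s\le t}|\chi^k(X_s)|>2\delta\sqrt t\Bigr)\le(H_++H_-)\,e^{-\delta^2/(256\gamma^2)} .
\]
The means of $H_\pm$ are bounded uniformly in $\gamma$. Taking expectations and letting $\gamma\to0$, we see that the left hand side vanishes a.s. The claim now follows from (F2).
\end{proof}

\section{Proof of the Invariance Principle}\label{sec:proof}

We first treat the moment of order $2p$, for any $p<\infty$. Put $\alpha=\frac12-\frac1{2p}$, and for a path $w$ and an interval $I$ let
\[
[w]_I:=\sup_{s<t,\ s,t\in I}\frac{|w_t-w_s|}{(t-s)^\alpha}.
\]
The next lemma belongs to the theory of temporal regularity of stochastic integrals, see \cite{OV}. We give a direct proof, which combines arguments of Hedberg and Lenglart.

\begin{lemma}\label{lem:holder}
Let $M$ be a continuous martingale with $d\langle M\rangle_s=\gamma_s\,ds$, and let $T$ be a stopping time. Then $E[M]_{[0,T]}^{2p}\le C_p\,E\int_0^T\gamma_s^p\,ds$.
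\end{lemma}
\begin{proof}
For $p=1$ this is Doob's inequality. Let $p>1$, stop $M$ at $T$, and put $Z=\int_0^\infty\gamma^p$. For a dyadic interval $I$, let $M_I$ be the increment of $M$ and $\gamma_I$ the mean of $\gamma$. Since $\alpha>0$, chaining gives $[M]\le C\sup_I|I|^{-\alpha}|M_I|$. By the Burkholder--Davis--Gundy inequality,
\[
E[M]^{4p}\le CE\sum_I|I|^2\gamma_I^{2p}=CE\int_0^\infty\sum_{I\ni s}|I|\gamma_I^{2p}\,ds .
\]
For $s\in I$ we have $\gamma_I^p\le\min(\gamma^*(s)^p,Z/|I|)$, where $\gamma^*$ is the Hardy--Littlewood maximal function. So the inner sum is at most $4Z\gamma^*(s)^p$, and $E[M]^{4p}\le CE[Z^2]$. Apply this to $M$ stopped when $\int\gamma^p$ reaches $x$. We get
\[
P([M]^{2p}>x)\le P(Z\ge x)+Cx^{-2}E[(Z\wedge x)^2],
\]
and we integrate in $x$.
\end{proof}

\begin{lemma}\label{lem:exc}
Let $W\in\mathcal G$, $T=\min\{j\ge1:\psi_j\in W\}$ and $\Xi=1_W(\psi_0)[X]^{2p}_{[0,T]}$. Then $\mathbf E[\Xi]\le C\,\E_\mu[\Lambda^p]$, where $C=C(d,p)$ does not depend on $W$.
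\end{lemma}
\begin{proof}
By recurrence $T<\infty$ a.s.\ on $\{\psi_0\in W\}$. The event $\{\psi_0\in W,\ T=N\}$ is invariant under $r_N$. By (F3), each coordinate satisfies $2[X^i]_{[0,N]}\le[M^i]_{[0,N]}+[M^i]_{[0,N]}\circ r_N$. Summing over $N$, and using Lemma \ref{lem:holder} and Kac's formula,
\[
\mathbf E[\Xi]\le C\sum_i\mathbf E\bigl[1_W(\psi_0)[M^i]_{[0,T]}^{2p}\bigr]\le C\,\mathbf E\Bigl[1_W(\psi_0)\int_0^T\Lambda^p(\psi_s)\,ds\Bigr]\le C\,\E_\mu[\Lambda^p].\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:UI}
Let $Y_N=X_N^*/\sqrt N$. For almost all $\omega$,
\[
\lim_{K\to\infty}\limsup_{N\to\infty}\E_0^\omega\bigl[Y_N^{2p};\,Y_N\ge K\bigr]=0 .
\]
\end{proposition}
\begin{proof}
Write $\|\cdot\|$ for the norm of $L^{2p}(\PR_0^\omega)$. For $L\in\mathbb N\cup\{\infty\}$ let $f_L(\omega)=\sup\|Y_N\|$, the supremum being over integers $1\le N\le L$. For finite $L$ this is a.s.\ finite, by Lemma \ref{lem:exc} with $W=\Omega$. Given $m>0$, take $W=\{f_L\le m\}$, and let $\Xi_j$ be the variable $\Xi$ shifted by time $j$.

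Let $\omega\in W$, $N\le L$ and $K>0$, and let $\sigma$ be the first time at which $|X|=K\sqrt N$. On the event $\{Y_N\ge K\}=\{\sigma\le N\}$, let $j$ be the last integer less than $\sigma$ with $\psi_j\in W$. Let $S$ be the first integer at least $\sigma$ with $\psi_S\in W$. Then
\[
X_N^*\le K\sqrt N+N^\alpha\,\Xi_j^{1/(2p)}+1_{\{S\le N\}}\sup_{s\le N}|X_{S+s}-X_S| .
\]
The strong Markov property at $S$ and the definition of $W$ give
\begin{equation}\label{eq:good}
\|Y_N1_{\{Y_N\ge K\}}\|\le(K+m)\,\PR_0^\omega(Y_N\ge K)^{1/(2p)}+\Bigl(\frac1N\,\E_0^\omega\max_{j<N}\Xi_j\Bigr)^{1/(2p)} .
\end{equation}

We first show that $f_\infty<\infty$ a.s. By Corollary \ref{cor:law} there is $K_0(\omega)<\infty$ with $\PR_0^\omega(Y_N\ge K_0)\le16^{-2p}$ for all $N$. By Lemma \ref{lem:exc} and the maximal ergodic theorem for Markov operators, we have $\sup_N\frac1N\sum_{j<N}\E_0^\omega[\Xi_j]\le(m/4)^{2p}$ outside a set of measure $Cm^{-2p}\E_\mu[\Lambda^p]$. Suppose that $\omega\in W$ lies outside that set and that $8K_0(\omega)\le m$. Then \eqref{eq:good} with $K=m/8$ gives $f_L(\omega)\le(\frac18+\frac9{128}+\frac14)m<m/2$. Hence
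\[
\mu(m/2<f_L\le m,\ 8K_0\le m)\le Cm^{-2p}\,\E_\mu[\Lambda^p].
\]
For finite $L$ we sum over $m=2^im_0$, $i\ge1$, and obtain
\[
\mu(f_L>m_0)\le\mu(8K_0>m_0)+Cm_0^{-2p}\,\E_\mu[\Lambda^p].
\]
The right hand side does not depend on $L$. Letting $L\to\infty$ and then $m_0\to\infty$ proves $f_\infty<\infty$ a.s.

Now use \eqref{eq:good} with $L=\infty$ and an integer $m\ge f_\infty(\omega)$. For every $b$ we have $\max_{j<N}\Xi_j\le b+\sum_{j<N}\Xi_j1_{\{\Xi_j>b\}}$. So, by the ergodic theorem for Markov operators,
\[
\limsup_{N\to\infty}\frac1N\,\E_0^\omega\max_{j<N}\Xi_j\le\inf_{b\in\mathbb N}\mathbf E[\Xi;\,\Xi>b]=0 .
\]
By Corollary \ref{cor:law}, the other term in \eqref{eq:good} has upper limit at most $C(K+m)e^{-cK^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Admissibility is preserved when $\Phi(\rho)$ is replaced by $\Phi(c\rho)$. By Corollary \ref{cor:law}, it is therefore enough to show that $\Phi(X_t^*/\sqrt t)$ is uniformly integrable under $\PR_0^\omega$ as $t\to\infty$.

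In case (D) this follows from Proposition \ref{prop:UI}. In case (A) we apply Proposition \ref{prop:exp} to $\phi=\pm x_i$ with $T=(2+\|\Lambda\|_\infty)t$. It gives $\PR_0^\omega(X_t^*>\rho\sqrt t)\le C(\omega)e^{-c\rho^2}$ for all $t$ and $\rho$. This bound in case (A), and Proposition \ref{prop:tail} in cases (B) and (C), imply $\sup_{t\ge1}\E_0^\omega[\Phi(X_t^*/\sqrt t)^2]<\infty$. None of the exceptional sets depends on $\Phi$ or $F$.
\end{proof}

\section{Optimality of the Range}\label{sec:opt}

In case (A), a function which is not admissible satisfies $\log\Phi(\rho)\ge c\rho^2$ along a sequence $\rho\to\infty$. A large constant coefficient then proves Theorem \ref{thm:sharp}. From now on $p<\infty$ and $\Phi$ is not admissible.

By a \emph{block} we mean a function $b:\R^d\to(0,\infty)$ with the following properties. It is periodic with a cubic period cell, bounded above and away from zero, locally constant off a closed null set, and equal to $1$ outside a closed periodic set $Z$. Its \emph{cost} is the mean of $1_Z(b^p+b^{-q})$. If $q=\infty$ we require $b\ge1$ and omit all terms with exponent $-q$. The cost dominates the density of $Z$. We write $P_x^b$ for the law of the diffusion generated by $\nabla\cdot(b\nabla\,)$.

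\begin{proposition}\label{prop:block}
There is $c_0(d)>0$ with the following property. For all $\eps,A>0$ there are a block $b$ of cost at most $\eps$, numbers $t,\rho>0$, and a periodic set $\Sigma$ of density at least $c_0$, such that
\[
\Phi(\rho)\,P_x^b\bigl(|X_t-x|>2\rho\sqrt t\bigr)>A,\qquad x\in\Sigma .
\]
\end{proposition}

\subsection{A tree of insulated wires}

Let $R=2^J$ with $J$ large. Consider the open dyadic subcubes of $Q_0=(-R/2,R/2)^d$ of generations $k=0,\dots,J$, with sides $\ell_k=2^{J-k}$. The cubes of side $1$ are called \emph{leaves}. Below we choose relative widths $s_k$ and conductivities $K_k\ge1\ge\delta_k$, depending on $J$. They will satisfy $\delta_J\ge s_J^2$ and $\sum_ks_k\to0$ as $J\to\infty$. In each of the three sequences, the ratios of consecutive terms will be bounded above and below uniformly in $J$. We put $w_k=s_k\ell_k$, and write $\ell_Q,w_Q,\dots$ for the values at the generation of $Q$. Constants do not depend on $J$.

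Let $Q$ have centre $c$. Its \emph{skeleton} $S_Q$ is the union of the $2^d$ polygonal paths from $c$ to the points $c+\frac14\ell_Q(\pm1,\dots,\pm1)$ which change the coordinates one at a time, in the order $1,\dots,d$. These paths end at the centres of the children of $Q$. The skeleton has distance $\ell_Q/4$ from $\partial Q$. Since $d\geq 2$, it avoids all cubes two or more generations below $Q$. Define the \emph{wire} and the \emph{sheath} of $Q$ by
\[
T_Q=\{\dist(\cdot,S_Q)\le w_Q\},\qquad Z_Q=\{\dist(\cdot,S_Q)\le2w_Q\}\subset Q .
\]
A point $x$ of a leaf is \emph{free} if $\dist(x,S_Q)>20\sqrt d\,w_Q$ for all $Q\ni x$. A cube is \emph{active} if it contains a free point. Ancestors of active cubes are active. The points which are not free fill a fraction $O(\sum s_k^n)=o(1)$ of $Q_0$.

Let $Q'$ be active, and let $Q\ne Q'$ be a cube with $\ell_Q\ge\ell_{Q'}$ which is not the parent of $Q'$. Then
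\begin{equation}\label{eq:sep}
\dist(Z_Q,S_{Q'})\ge\ell_{Q'}/8 .
\end{equation}
This is clear if the cubes are disjoint. Otherwise $\dist(S_Q,S_{Q'})\ge\ell_{Q'}/4$, so a failure of \eqref{eq:sep} forces $\ell_{Q'}<16w_Q$. All of $Q'$ would then be within $20\sqrt d\,w_Q$ of $S_Q$, a contradiction. In particular, the sheaths of two distinct active cubes meet only if one cube is the parent of the other.

Let $T$ and $Z$ be the unions of the active wires and of the active sheaths. With $Q$ ranging over active cubes, set
\[
b(x)=\max\{K_Q:x\in T_Q\}\ \text{ on }T,\qquad b(x)=\min\{\delta_Q:x\in Z_Q\}\ \text{ on }Z\setminus T,
\]
and $b=1$ on the rest of $Q_0$. Extend $b$ periodically. This block is even in $x_1$, and its cost is at most
\begin{equation}\label{eq:cost}
C(d)\sum_ks_k^n\bigl(K_k^p+\delta_k^{-q}\bigr).
\end{equation}

\subsection{Reaching the root}

Let $\sigma$ be the hitting time of the closed ball of radius $w_0$ about the point $-\frac R4(1,\dots,1)\in S_{Q_0}$. By the reflection principle in the hyperplane $x_1=0$,
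\begin{equation}\label{eq:refl}
P_x^b(|X_t-x|>R/4)\ge\tfrac12P_x^b(\sigma\le t)\qquad\text{if }x_1>R/4 .
\end{equation}
The potential $u(x)=E_x^b[e^{-\sigma}]$ satisfies $\nabla\cdot(b\nabla u)\le u$ in $\R^d$, with equality outside the target ball. Put $f=-\log u\ge0$. Testing with $\eta^2/u$ gives Moser's logarithmic estimate
\begin{equation}\label{eq:log}
\int\eta^2b|\nabla f|^2\le4\int\bigl(b|\nabla\eta|^2+\eta^2\bigr)
\end{equation}
for Lipschitz $\eta$ with compact support. For an active cube put $g_Q=\ell_Q\|\nabla f\|_{T_Q,2}$. For an active leaf put $G_Q=\sum_{Q'\supseteq Q}g_{Q'}$.

\begin{lemma}\label{lem:leaf}
Let $Y=s_J^{2-n}/\delta_J+\int_{s_J}^1r^{1-n}\,dr$. Every active leaf $Q$ contains a ball of radius $2^{-8}$ on which $u\ge cY^{-1}e^{-CG_Q}$.
\end{lemma}
\begin{proof}
For any active $Q$, let $f_Q$ be the largest mean of $f$ over a ball of radius $w_Q$ centred on $S_Q$. Sum the $L^1$ Poincar\'e inequality along a chain of overlapping balls. This shows that any two of these means differ by at most $Cw_Q^{1-d}\int_{T_Q}|\nabla f|\le Cg_Q$. The centre of an active child $Q'$ lies on both skeletons. The Poincar\'e inequality on the larger of the two balls centred there gives $f_{Q'}\le f_Q+C(g_Q+g_{Q'})$. Since $f=0$ on the target ball, $f_Q\le CG_Q$ for every active leaf.

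Fix such a leaf, with centre $c$. Put $z=x_1-c_1-1/8$, let $r$ be the distance to the line $c+\R e_1$, and write $w=s_J$ and $r_1=1/32$. By \eqref{eq:sep} and the shape of the skeletons of $Q$ and its parent, only one segment of the tree affects the cylinder $\{|z|,r<2r_1\}$. There $b=b(r)$ equals $K_J$ for $r<w$, $\delta_J$ for $w<r<2w$, and $1$ beyond. Let $\bar u(r)$ be the mean of $u\cos(\pi z/2r_1)$ over the lateral surface $|z|<r_1$ of radius $r$. By the trace inequality on the wire, the mean of $f$ over the surface of radius $w$ is at most $C(f_Q+g_Q)$. Jensen's inequality gives $\bar u(w)\ge ce^{-CG_Q}$.

Test the equation with $\cos(\pi z/2r_1)$ times a non-negative function of $r$. Since $u\ge0$ and $b\le1$ for $r>w$, we obtain weakly
\[
(br^{n-1}\bar u')'\le Cr^{n-1}\bar u\qquad\text{on }(w,r_1).
\]
Let $y(r)=\int_r^{r_1}dr'/(b(r')r'^{\,n-1})$, so that $y(w)\le Y$. Let $\zeta$ solve the corresponding equality, with the same Cauchy data as $y$ at $r_1$. We have
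\[
\int_w^{r_1}y\,r^{n-1}\,dr\le\int_w^{r_1}\frac r{b}\,dr\le1+\frac{2w^2}{\delta_J}\le3 .
\]
So Gronwall's lemma gives $y\le\zeta\le Cy$. By comparison, $\bar u(r_1/2)\ge\bar u(w)\zeta(r_1/2)/\zeta(w)\ge c\,\bar u(w)/Y$. Hence $u\ge c\,\bar u(w)/Y$ at some point with $|z|<r_1$ and $r=r_1/2$. Within distance $r_1/4$ of this point $\Delta u=u$, and Harnack's inequality ends the proof.
\end{proof}

We bound $G_Q$ in two ways. Let $\eta_Q=1\wedge(2-\dist(\cdot,S_Q)/w_Q)^+$.

\begin{lemma}\label{lem:g}
(i) For every active $Q$ of generation $k$,
\[
g_Q^2\le C\Bigl(1+\frac{\delta_k}{K_ks_k^2}+\frac{\ell_k^2}{K_k}\Bigr).
\]
(ii) Suppose that a Lipschitz function $\eta$ with compact support equals $1$ on $T$ and satisfies $\int(b|\nabla\eta|^2+\eta^2)\le\mathcal LR^d$. Put $\mathcal R=\sum_k\ell_k^2/(K_ks_k^n)$. Then
\[
\sum_{Q\text{ active leaf}}G_Q^2\le C\mathcal L\mathcal RR^d,\qquad\int_{\R^d}E_x^b[e^{-\sigma/2}]\,dx\le2\mathcal LR^d .
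\]
One can always take $\mathcal L=C\sum_ks_k^n(1+\delta_kw_k^{-2})$.
\end{lemma}
\begin{proof}
(i) Let $\eta'$ be the maximum of $\eta_{Q'}$ over $Q$, its parent and its active children. Put $\eta=\eta'\cdot\bigl(1\wedge(2-100\dist(\cdot,S_Q)/\ell_k)^+\bigr)$. Any other active sheath which meets the support of $\eta'$ belongs to the grandparent, a sibling or a grandchild of $Q$. The skeletons of these cubes are at distance at least $\ell_k/16$ from $S_Q$, so their sheaths miss the support of $\eta$. On that support we therefore have $b|\nabla\eta|^2\le CK_k\ell_k^{-2}$ in $T$, where $\eta'=1$, and $b|\nabla\eta|^2\le C\delta_kw_k^{-2}$ outside $T$. The support has volume at most $C|T_Q|$. Since $\eta=1$ and $b\ge K_k$ on $T_Q$, the claim follows from \eqref{eq:log}.

(ii) We have $|T_Q|\ge cs_Q^n|Q|$, and no point lies in more than two active wires. So \eqref{eq:log} gives
\[
\sum_{Q\text{ active}}|Q|\,g_Q^2\,K_Qs_Q^n\ell_Q^{-2}\le C\mathcal LR^d .
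\]
A cube $Q$ contains $|Q|$ leaves, so the first bound follows by Cauchy--Schwarz. Next, $\frac12\int E_x^b[e^{-\sigma/2}]\,dx$ is the capacity of the target ball for the form $\int(b|\nabla v|^2+\frac12v^2)$, and $\eta$ is a competitor. For the last assertion take $\eta=\max\eta_Q$ over all active cubes, whose gradient vanishes on $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
Fix $\eps\in(0,1)$. In all cases we take $K_k=(\eps_k/s_k^n)^{1/p}$, where $\eps_k=\eps/J$ in case (C) and $\eps_k=\eps(k+1)^{-2}$ otherwise. With the choices below, \eqref{eq:cost} is at most $C(d)\eps$ for large $J$, which is enough. All other constants may depend on $\eps$. For large $J$, at least $R^d/5$ active leaves lie in $\{x_1>R/4\}$, and we use only these.

\emph{Case (B).} With $M=8/(2-n/p-n/q)$, take
\[
s_k=R^{-2/(2-n/q)}(k+1)^M,\qquad\delta_k=(s_k^n/\eps_k)^{1/q}.
\]
Lemma \ref{lem:g}(i) gives
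\[
g_Q^2\le C\bigl(1+\eps_k^{-2}s_k^{-(2-n/p-n/q)}+\eps_k^{-1}4^{-k}R^2s_k^{n/p}\bigr)\le C\bigl(1+R^{2(1-\vartheta)}(k+1)^{-4}\bigr).
\]
Thus $G_Q\le CR^{1-\vartheta}$. Also $\log Y\le CJ$. On the balls of Lemma \ref{lem:leaf} we get $u\ge2e^{-t}$ with $t=CR^{1-\vartheta}$. There $P_x^b(\sigma\le t)\ge u(x)-e^{-t}\ge e^{-t}$.

\emph{Case (C).} Use the same formulas with $M=0$. Now $R^2s_k^{n/p}=1$ and $1/p+1/q=2/n$, so $g_Q^2\le CJ^{2/n}$ and $G_Q\le CJ^{d/n}$. As before, $P_x^b(\sigma\le t)\ge e^{-t}$ on the balls, with $t=CJ^{d/n}$.

\emph{Case (D).} We arrange that
\begin{equation}\label{eq:D}
\mathcal L\le CR^{-2p},\qquad\mathcal R\le CR^{2p},\qquad Y\le CR^{2p}.
\end{equation}
Suppose first that $n/p+n/q>2$. We can choose $\nu\in(n-n/p,n)$ such that $n-2<\nu<n-2+n/q$ if $q<\infty$, and $\nu=n-2$ if $q=\infty$. Take
\[
s_k=R^{-2p/n}2^{-\gamma k},\qquad\gamma=2p\Bigl(\frac1\nu-\frac1n\Bigr),\qquad\delta_k=s_k^{\nu-n+2}.
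\]
Then $s_0^n=s_J^\nu=R^{-2p}$ and $\gamma(n-n/p)<\gamma\nu<2$. For $q<\infty$, the term $s_k^n\delta_k^{-q}$ is a positive power of $s_k$, so these terms contribute $o(1)$ to \eqref{eq:cost}. We have
\[
\mathcal L=C\sum_ks_k^n+C\sum_ks_k^\nu\ell_k^{-2},\qquad\mathcal R=\sum_k\eps_k^{-1/p}\ell_k^2s_k^{-(n-n/p)}.
\]
The first and third sums are bounded by a multiple of their terms with $k=0$, and the second by a multiple of its term with $k=J$. Also $Y\le Cs_J^{-\nu}$, because $\nu\ge n-2$ and $\nu>0$. This gives \eqref{eq:D}.

Suppose next that $(d,p,q)=(3,1,\infty)$. Take $\delta_k=1$ and $w_k=w:=e^{-R^2}$ for all $k$. Then $Y\le CR^2$ and $\mathcal R=\sum\ell_k^2/\eps_k\le CR^2$. In Lemma \ref{lem:g}(ii) use the maximum over active $Q$ of the logarithmic cutoffs
\[
1\wedge\Bigl(\frac{2\log\dist(\cdot,S_Q)}{\log w}-1\Bigr)^+ .
\]
Each has squared $H^1$ norm at most $C\ell_Q/\log(1/w)$. Since $\sum_Q\ell_Q\le CR^3$ and $b=1$ on $Q_0\setminus T$, we get $\mathcal L\le CR^{-2}$. So \eqref{eq:D} holds again.

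By \eqref{eq:D} and Lemma \ref{lem:g}(ii), at least $R^d/6$ of our leaves have $G_Q\le C$. On their balls $u\ge cR^{-2p}$. By the same lemma, $E_x^b[e^{-\sigma/2}]\le CR^{-2p}$ on at least half of the union of these balls. On that set, for a large constant $t$,
\[
P_x^b(\sigma\le t)\ge u(x)-e^{-t/2}E_x^b[e^{-\sigma/2}]\ge cR^{-2p}.
\]

\emph{Conclusion.} In each case the lower bound holds on a subset of $Q_0\cap\{x_1>R/4\}$ of volume at least $c_0(d)R^d$. Let $\Sigma$ be its periodic extension. The numbers $\rho_J=R/(8\sqrt t)$ tend to infinity and satisfy $\rho_{J+1}\le2\rho_J$. Given a large $\rho$, choose $J$ with $\rho\le\rho_J\le2\rho$. In case (B), $\rho_J$ is of order $R^{(1+\vartheta)/2}$, so $t\le C\rho^\beta$. In case (C), $J\le C\log\rho$. By \eqref{eq:refl}, for $x\in\Sigma$ the probability $P_x^b(|X_t-x|>2\rho\sqrt t)$ is at least
\[
\exp(-C\rho^\beta),\qquad\exp\bigl(-C(\log\rho)^{d/n}\bigr),\qquad c\rho^{-2p}
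\]
in cases (B), (C) and (D) respectively. Since $\Phi$ is not admissible, the product of this bound with $\Phi(\rho)$ is unbounded as $\rho\to\infty$.
\end{proof}

\subsection{Construction of the Random Medium}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For $j\ge1$ apply Proposition \ref{prop:block} with $\eps=2^{-j-1}$ and $A=j$. We obtain $b_j,t_j,\rho_j,\Sigma_j$, with period $R_j$. Let $U_j$ be independent and uniform on the tori $\R^d/R_j\Z^d$. Put $a_0=1$ and
\[
a_j(x)=a_{j-1}(x)\,b_j\bigl(U_j+\bar a_{j-1}^{-1/2}x/N_j\bigr).
\]
Here $\bar a_{j-1}$ is the homogenized matrix of $a_{j-1}$, and the scales $N_j$ are chosen inductively. The group $\R^d$ acts by translations on the product of the tori. By Fourier series, the action is ergodic if no non-trivial finite sum $\sum_j\bar a_{j-1}^{-1/2}z_j/(N_jR_j)$ with $z_j\in\Z^d$ vanishes. This excludes only countably many values of $N_j$ at each step, and we avoid them.

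By independence, the means of $a_j^p$, $a_j^{-q}$ and $a_j^{-1}$ are at most $\prod_i(1+2^{-i-1})\le2$. If $q=\infty$, then $a_j\ge1$. Since the homogenized matrix dominates the harmonic mean, $\bar a_j\ge\frac12\mathrm{Id}$.

Let $N_j\to\infty$ with the earlier scales fixed. We use the homogenization theorem for uniformly elliptic ergodic media and the locality of $G$-convergence \cite[Chapters 5 and 7]{JKO}. Almost surely, the fields $a_j(N_jx)$ $G$-converge to $b_j(U_j+\bar a_{j-1}^{-1/2}x)\,\bar a_{j-1}$. Their ellipticity constants do not depend on $N_j$. So, by the Nash--Aronson estimates, the corresponding diffusions started at $0$ converge in law \cite{St}. The limit is $\bar a_{j-1}^{1/2}(X-U_j)$ under $P^{b_j}_{U_j}$.

We can therefore choose first $N_j$, with $T_j:=N_j^2t_j\ge j$, and then $L_j>L_{j-1}+1$, where $L_0=0$, so that each of the following fails with probability at most $2^{-j}$:
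\begin{itemize}
\item[(i)] if $U_j\in\Sigma_j$, then $\Phi(\rho_j)\,P_0^{a_j}\bigl(|X_{T_j}|>\rho_j\sqrt{T_j},\ X^*_{T_j}<L_j\bigr)>j$;
\item[(ii)] $a_j=a_{j-1}$ on $B_{L_{j-1}}$.
\end{itemize}
For (ii) we used that $b_j=1$ outside a closed set of density at most $2^{-j-1}$.

By the Borel--Cantelli lemma, almost surely (i) and (ii) hold for all large $j$. Then $a=\lim a_j$ exists and equals $a_j$ on $B_{L_j}$ for large $j$, so $(a.3)$ holds. Fatou's lemma gives $(a.2)$ with $\lambda=\Lambda=a$. The events $\{U_j\in\Sigma_j\}$ are independent and have probability at least $c_0$, so infinitely many of them occur. For each large such $j$, the event in (i) has the same probability in the medium $a$ as in $a_j$. Hence $\E_0^\omega[\Phi(|X_{T_j}|/\sqrt{T_j})]>j$.
\end{proof}

\end{document}
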